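\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\dif}{\mathrm d}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\zin}{z_{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
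\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Navier--Stokes equations with arbitrarily rough noise]{Global existence, non-uniqueness and stationary solutions for Navier--Stokes equations with space-time white noise and its derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes system on $\T^d$, $d\geq2$, forced by $(-\Delta)^{-\gamma/2}$ applied to space-time white noise. For every $\gamma<d/2-1$ we construct infinitely many global probabilistically strong solutions from any divergence free distribution, and infinitely many mixing stationary solutions. The convective term is the common limit of all its smooth spatial regularizations. The range includes the critical and supercritical regimes, in particular the Landau--Lifshitz system. The solutions differ from the Stokes solution by a process with values in $C^\sigma$, for any $\sigma<\min\{d/2-1-\gamma,2+\gamma\}$, and this threshold is optimal. For space-time white noise in three dimensions we also construct infinitely many ergodic stationary paracontrolled solutions. Each of them can be reached from any initial distribution in any positive time.
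\end{abstract}

\maketitle

\section{Introduction}

A fluid at positive temperature is stirred by molecular collisions. Landau and Lifshitz \cite{LL87} modelled this by adding a white noise to the stress. Up to constants, their system is the member $\gamma=-1$ of the family
\begin{equation}\label{main}
\dif u+\dv(u\otimes u)\,\dif t+\nabla p\,\dif t=\Delta u\,\dif t+(-\Delta)^{-\gamma/2}\dif B,\qquad \dv u=0,
\end{equation}
on $\T^d$, $d\geq2$, where $B$ is a cylindrical Wiener process. The member $\gamma=0$ is driven by space-time white noise. Put
\[
s=\frac d2-1-\gamma,\qquad \beta=\frac{d+2}2,\qquad \sigma_*=\min\{s,\beta-s\}=\min\Big\{\frac d2-1-\gamma,\ 2+\gamma\Big\}.
\]
The stationary solution $z$ of the linear (Stokes) system has spatial regularity just below $-s$. We assume throughout that $s>0$, so $z$ is not a function. The equation is subcritical in the sense of \cite{Hai14} if $s<1$. If $s\geq\beta/2$, then even the Wick square of $z$ fails to exist. This happens for the Landau--Lifshitz system in every dimension.

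For $d=3$ and $\gamma=0$, Hofmanov\'a, Zhu and Zhu \cite{HZZ} constructed infinitely many global probabilistically strong paracontrolled solutions from any datum in $L^2\cup C^{-1+\kappa}$. They left open the long time behaviour, and they explained why the Landau--Lifshitz system is outside the existing theories. We treat the whole range $s>0$, remove the regularity assumption on the datum, and construct stationary solutions.

Paracontrolled calculus gives no meaning to \eqref{main} for $s\geq1$. We therefore use a definition which involves no ansatz. Let $|m|_r=\max_{|j|\leq r}\sup_\xi(1+|\xi|)^{|j|}|\partial^jm(\xi)|$. A \emph{cut-off sequence} is a sequence of Schwartz functions $m_n$ on $\R^d$ with $m_n\to1$ pointwise and $\sup_n|m_n|_r<\infty$ for every $r$. Examples are given by all spatial mollifiers, symmetric or not, and by Littlewood--Paley truncations. We write $\cN_m(u)=m(D)u\otimes m(D)u$.

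\begin{definition}\label{def}
A divergence free $u\in C(I;\mathcal D'(\T^d))$ is a \emph{solution} on the open interval $I$ if $\dv\cN_{m_n}(u)$ converges in $\mathcal D'(I\times\T^d)$ to one and the same limit for all cut-off sequences, and \eqref{main} holds in the sense of distributions with this limit as the convective term.
\end{definition}

No counterterm appears, and the coupling constant is not sent to zero. For a random $u$, the exceptional null set may not depend on the cut-off sequence. All velocity fields in this paper are real, divergence free and of zero mean.

\begin{theorem}\label{thm:ex}
Let $d\geq2$, $\gamma<d/2-1$ and $\sigma<\sigma_*$.
\begin{enumerate}
\item Let $\uin\in\mathcal D'(\T^d)$ be an $\mathcal F_0$-measurable velocity field, and let $\zin$ be the Stokes solution starting from it. There is a continuum of probabilistically strong solutions on $(0,\infty)$, with pairwise different laws, such that $u-\zin\in C([0,\infty);C^\sigma)$ and $u(0)=\uin$.
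\item There is a continuum of stationary, mixing, probabilistically strong solutions on $\R$, with pairwise different laws, such that $u-z\in C(\R;C^\sigma)$.
\end{enumerate}
In both cases the Leray projection of the convective term is a continuous adapted process with values in $\mathcal D'(\T^d)$ on the open time interval.
\end{theorem}

By the last statement, the convective term does not alter the martingale part of $u$. The exponent $\sigma_*$ cannot be improved.

\begin{theorem}\label{thm:sharp}
Let $\sigma>\sigma_*$. The following holds almost surely.
\begin{enumerate}
\item If $s\geq1/3$, there is no solution with $u-z\in C(I;C^\sigma)$ on any open interval $I$, adapted or not.
\item If $0<s<1/3$, a solution with $u-z\in C([0,T];C^\sigma)$ is determined by $u(0)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In every dimension $d\geq2$ and for every $\kappa>0$, the Landau--Lifshitz system has infinitely many global solutions from each initial distribution, and infinitely many stationary solutions, with $u-z\in C((0,\infty);C^{1-\kappa})$. It has none with $C^{1+\kappa}$ in place of $C^{1-\kappa}$.
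\end{corollary}

In the setting of \cite{HZZ} we also obtain stationary solutions and arbitrary data within the paracontrolled class of that paper, which is recalled in Section~\ref{s:notion}.

\begin{theorem}\label{thm:para}
Let $d=3$ and $\gamma=0$.
\begin{enumerate}
\item There are infinitely many ergodic stationary paracontrolled solutions with different laws. They are adapted to the filtration generated by the noise and one independent uniform random variable.
\item Let $\uin\in\mathcal D'(\T^3)$ be an $\mathcal F_0$-measurable velocity field, let $T>0$, and let $\bar u$ be an adapted paracontrolled solution on $(0,\infty)$. There is an adapted $u\in C([0,\infty);\mathcal D')$ which is a paracontrolled solution on $(0,\infty)$ and satisfies $u(0)=\uin$ and $u=\bar u$ on $[T,\infty)$. Moreover, infinitely many probabilistically strong paracontrolled solutions with different laws start from $\uin$.
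\end{enumerate}
\end{theorem}

\subsection{Singular SPDEs}
For $d=2$ and $\gamma=0$, global solutions were found by Da~Prato and Debussche \cite{DD02}. For $d=3$ and $\gamma=0$, the local theory is due to Zhu and Zhu \cite{ZZ15}, based on \cite{Hai14,GIP15}, and global existence to \cite{HZZ}. L\"u and Zhu proved sharp non-uniqueness for $d=2$, $\gamma=0$ in \cite{LZ23}. In \cite{LZ24} they constructed infinitely many ergodic stationary solutions for $d=2$ and $0\leq s<1/3$, and left the three dimensional case for future work. These are the results closest to ours. For the Landau--Lifshitz system, the works \cite{JP24,KRYZ25} study truncated equations with a vanishing coupling constant.

\subsection{Convex integration}
Defining a nonlinearity as the common limit over Fourier cut-offs goes back to Christ \cite{Chr05}, who also allows non-smooth cut-offs. The drift of an energy solution \cite{GJ13} is defined in a similar way. For deterministic Navier--Stokes solutions of negative regularity with such products, see Cheskidov and Hou \cite{CH26} and the references there. Convex integration was applied to supercritical SPDEs, namely to the surface quasi-geostrophic equation, in \cite{SQG,HLZZ}. In these constructions the error is cancelled by the self-interaction of deterministic oscillations. Our proof of Theorem~\ref{thm:para} is of that kind. It uses the intermittent jets of \cite{BCV}, the idea from \cite{BCV} of joining two given solutions, and the splitting of the perturbation into a smooth and an irregular part from \cite{HZZ}.

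\subsection{Decomposition}
For Theorem~\ref{thm:ex} we use the noise itself as the building block. Let $z_\lambda$ be the part of $z$ at frequency $\lambda$, which has size $\lambda^s$. For a smooth symmetric trace-free matrix field $A$, let $w$ be the Leray projection of $\lambda^{-2s}Az_\lambda$. Then $w\to0$ in $C^\sigma$ for $\sigma<s$, so $w\otimes w$ is negligible. But by a law of large numbers, $w\otimes z+z\otimes w$ converges to a positive multiple of $A$. The error is thus cancelled by a term which is \emph{linear} in the perturbation, and rougher noise makes this cheaper. That small oscillating shifts can change a resonant product is familiar from support theorems, see \cite{CF18}.

We write $u=z+\bar v+y+\sum_qw_q$. The smooth field $y$ carries the initial condition, and the $w_q$ are as above. The field $\bar v$ is needed only for $s\geq\beta/2$. In that range the low modes of $z_\lambda\otimes z_\lambda$ fluctuate at size $\lambda^{2s-\beta}$, which is not summable. These fluctuations must be cancelled at every scale and for all cut-offs at once. We do so by letting $A$ depend on the frequency as well. The cost is $\lambda^{s-\beta}$, which explains the second entry in $\sigma_*$.

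\subsection{Final remarks}
We do not claim that the solutions of Theorem~\ref{thm:ex} are paracontrolled, that they are Markov, or that they are limits of the equations with mollified noise. Their abundance shows that Definition~\ref{def} does not select a physical dynamics. We do not treat the endpoint $\sigma=\sigma_*$, or controlled solutions for $1/2<s<1$.

\subsubsection*{Organization of the paper}
Section~\ref{s:pre} contains the preliminaries. In Section~\ref{s:setup} we deduce Theorem~\ref{thm:ex} from two propositions, proved in Sections~\ref{s:square} and~\ref{s:iter}. Theorems~\ref{thm:sharp} and~\ref{thm:para} are proved in Sections~\ref{s:sharp} and~\ref{s:para}. The appendices are used only in Section~\ref{s:para}.

\section{Preliminaries}\label{s:pre}

\subsection{Function spaces}
The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized measure, and matrices carry the Hilbert--Schmidt norm. We write $T^\sym=T+T^{\mathsf T}$ and $\cL=\partial_t-\Delta$. The Leray projection $\PP$ has the symbol $\Pi(\xi)=\mathrm{Id}-\xi\otimes\xi/|\xi|^2$, with $\Pi(0)=0$. The usual inverse divergence $\cR$ is a multiplier of order $-1$ with symmetric trace-free values, and $\dv\cR f=f-\hat f(0)$. The projection onto frequencies $|k|\leq n$ is $P_{\leq n}$.

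The letters $\lambda,\mu,\nu$ denote elements of $\{1,2,4,\dots\}$, and $\kappa>0$ is small. We fix a smooth radial $\psi\geq0$, supported in $\{1/2\leq|\xi|\leq2\}$, with $\sum_\lambda\psi(\xi/\lambda)=1$ for $|\xi|\geq1$. The Besov space $B^\alpha_p=B^\alpha_{p,\infty}$ is the closure of the smooth functions, and $C^\alpha=B^\alpha_\infty$. The space $C_IE=C(I;E)$ carries the topology of locally uniform convergence. Pathwise estimates are locally uniform in time, with random constants.

For $M\in\mathbb N$, let $\cH^{-M}$ consist of the distributions on $I\times\T^d$, modulo those independent of $x$, for which
\[
\|F\|_{M,\chi}=\sum_{k\neq0}|k|^{-M}\|\chi\hat F(\cdot,k)\|_{H^{-M}(\R)}<\infty\qquad\text{for all }\chi\in C_c^\infty(I).
\]
This is a Fr\'echet space. We fix increasing seminorms $\|\cdot\|_{(q)}$, $q\geq0$, which generate its topology, each a maximum of finitely many $\|\cdot\|_{M,\chi}$.

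The second and fourth moments of the uniform probability measure on the sphere give, for symmetric trace-free $A$,
\begin{equation}\label{sphere}
\int_{\mathbb S^{d-1}}\Pi(\theta)A\Pi(\theta)\,\dif\theta=c_dA,\qquad c_d=1-\frac2d+\frac2{d(d+2)}\geq\frac14.
\end{equation}

\subsection{Products}
An \emph{array} is a family of matrices $F(t,k,l)$, $k,l\in\Z^d$, continuous in $t\in I$, with $|F|\lesssim(1+|k|+|l|)^{M_0}$ for some $M_0$. The main example is
\[
\cW[f,g](t,k,l)=\hat f(t,l)\otimes\hat g(t,k-l).
\]
Put $\langle F(k),b\rangle_\lambda=\int\sum_lb(t,l/\lambda)F(t,k,l)\,\dif t$. We say that $F$ has \emph{order $\alpha$} if there is $M$ such that, for every compact $S\subset I\times(\R^d\setminus\{0\})$,
\begin{equation}\label{order}
|\langle F(k),b\rangle_\lambda|\leq C_S|k|^M\lambda^\alpha\|b\|_{C^M}
\end{equation}
for all $k\neq0$, all $\lambda$ and all smooth $b$ supported in $S$. For symbols such as $b$, the norm $\|b\|_{C^M}$ is the classical one. For random arrays, $M_0$ and $M$ are required to be deterministic.

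\begin{lemma}\label{l:order}
\begin{enumerate}
\item It suffices to check \eqref{order} for $\lambda\geq\lambda_0(S)$ and $0<|k|\leq\lambda^\delta$, with any fixed $\delta>0$.
\item If $F$ has order $\alpha$, so do $F^*(t,k,l)=F(t,k,k-l)^{\mathsf T}$ and $\Pi(l)F\Pi(k-l)$.
\item If $f\in C_IC^{\alpha_1}$ and $g\in C_IC^{\alpha_2}$, then $\cW[f,g]$ has order $-\alpha_1-\alpha_2$.
\item If $u$ is a velocity field and $\cW[u,u]$ has negative order, there are $M'$ and $u^{\otimes2}\in\cH^{-M'}$ such that $\cN_{m_n}(u)\to u^{\otimes2}$ in $\cH^{-M'}$ for every cut-off sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the remaining cases $\lambda\lesssim|k|^{1/\delta}$, and the polynomial bound gives \eqref{order} with a larger $M$.

(2) By (1), let $\lambda$ be large and $|k|\leq\lambda^{1/2}$. The first operation replaces $b$ by $b(t,k/\lambda-\xi)$. The second multiplies $b$ by entries of $\Pi(\xi)$ and $\Pi(k/\lambda-\xi)$. Both are uniformly bounded in $C^M$.

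(3) In the same range $|l|\simeq|k-l|\simeq\lambda$. Apply the Cauchy--Schwarz inequality and Parseval's identity.

(4) The $k$-th coefficient of $\cN_{m_n}(u)$, tested against $\varphi(t)$, equals
\begin{equation}\label{dyadic}
\sum_\lambda\big\langle\cW[u,u](k),\ \varphi(t)\psi(\xi)m_n(\lambda\xi)m_n(k-\lambda\xi)\big\rangle_\lambda.
\end{equation}
On $\supp\psi$ we have $\lambda\lesssim|k|(1+|k-\lambda\xi|)$. So the $C^M$-norm of the test symbol is $O(|k|^M\|\varphi\|_{C^M})$, uniformly in $n$ and $\lambda$. Each term of \eqref{dyadic} is a finite sum and converges as $n\to\infty$. Dominated convergence proves the claim with $M'=2M+d+1$.
\end{proof}

\subsection{Stochastic objects}
We take $B$ two-sided, with values in the divergence free fields of zero mean. The normal filtration $(\mathcal F_t)$ is generated by the increments of $B$ up to time $t$. For the Cauchy problem we add $\uin$, which is independent of the increments after time $0$. \emph{Probabilistically strong} means adapted to this filtration. A \emph{factor} is an adapted random object on $\R$ which is a measurable function of the noise commuting with time shifts. Factors are stationary and mixing, jointly with the noise, because the noise is.

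The process $z$ is a Gaussian factor with
\[
\E\,\hat z(t,l)\otimes\hat z(t',l')=\mathbf 1_{l+l'=0}\,c(l)e^{-|l|^2|t-t'|}\Pi(l),\qquad c(\xi)=\tfrac12|\xi|^{2s-d},\quad c(0)=0.
\]
By Kolmogorov's criterion, $z\in C_\R C^{-s-\kappa}\cap C^{1/4}_{\rm loc}(\R;C^{-s-1})$. We also need a version of $z$ which is differentiable in time. Let $\bar z$ have the coefficients $|l|^{n_0}\int_{t-|l|^{-n_0}}^t\hat z(r,l)\,\dif r$. They differ from those of $z$ by $O(|l|^{s+1-n_0/4})$. So we can fix $n_0$, and then $N$, such that the factor $\bar z$ satisfies
\[
\bar z-z\in C_\R C^2,\qquad \bar z\in C^1(\R;C^{-N}).
\]
We put $\cV^\sigma(I)=C_IC^\sigma\cap C^1(I;C^{-N})$ and
\[
X(t,k,l)=\cW[z,z](t,k,l)-\mathbf 1_{k=0}\,c(l)\Pi(l).
\]
The next estimate holds for all test symbols simultaneously. It therefore applies to symbols which depend on $z$.

\begin{lemma}\label{l:gauss}
Almost surely, for every $\kappa>0$ and every compact $S\subset\R\times(\R^d\setminus\{0\})$,
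\[
|\langle X(k),b\rangle_\lambda|\lesssim(1+|k|)^d\lambda^{2s-\beta+\kappa}\|b\|_{C^d}
\]
for all $\lambda$, all $0\leq|k|\leq\lambda^{1/2}$ and all smooth $b$ supported in $S$. In particular, $\cW[z,z]$ has order $2s-\beta+\kappa$.
\end{lemma}

\begin{proof}
It is enough to treat countably many $\kappa$ and $S$, and large $\lambda$. Let $(e_j)_{j\in\Z^{d+1}}$ be the exponential basis of a cube containing $S$ in its interior, and let $Y_{\lambda,k,j}=\langle X(k),\mathbf 1_Se_j\rangle_\lambda$. By Wick's formula, the centered variables $X(t,k,l)$ and $X(t',k,l')$ are uncorrelated unless $l'\in\{l,k-l\}$. For $|l|\simeq\lambda$ their covariance is $O(\lambda^{4s-2d}e^{-c'\lambda^2|t-t'|})$ with $c'>0$. Hence
\[
\E|Y_{\lambda,k,j}|^2\lesssim\lambda^d\lambda^{4s-2d}\lambda^{-2}=\lambda^{4s-2\beta}.
\]
Since $2d>d+1$, the sum
\[
\sum_{\lambda,k,j}\lambda^{-2(2s-\beta+\kappa)}(1+|k|)^{-2d}(1+|j|)^{-2d}|Y_{\lambda,k,j}|^2
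\]
has finite expectation. Now expand $b=\sum_jb_je_j$, where $\sum_j(1+|j|)^{2d}|b_j|^2\lesssim\|b\|_{C^d}^2$, and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Convex integration set-up and results}\label{s:setup}

The first proposition provides a field close to $z$ whose square exists.

\begin{proposition}\label{p:square}
For every $\sigma<\beta-s$ there is a velocity field $\bar v\in\cV^\sigma(\R)$ which is a factor, satisfies $P_{\leq1}\bar v=0$, and is such that $\cW[z+\bar v,z+\bar v]$ has negative order.
\end{proposition}

The second one is the iteration step. It is a pathwise statement on the event of Lemma~\ref{l:gauss}. Let $I$ be $\R$ or $(0,\infty)$, and let $c_*=2c_d\int\psi(\xi)c(\xi)\,\dif\xi$.

\begin{proposition}\label{p:iter}
Let $|\sigma|<s$, $M>2d+3s+3$ and $u\in z+C_IC^\sigma$. Let $A$ be a real symmetric trace-free matrix field of zero mean, with finitely many Fourier modes in $x$, which is smooth on $\bar I\times\T^d$. Put
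\[
w_\lambda=c_*^{-1}\lambda^{-2s}\,\PP\big(A\,\psi(D/\lambda)\bar z\big).
\]
Then, as $\lambda\to\infty$,
\begin{gather}
w_\lambda\to0\quad\text{in }\cV^\sigma(\bar I),\label{it1}\\
(w_\lambda\otimes u)^\sym+w_\lambda\otimes w_\lambda\to A\quad\text{in }\cH^{-M},\label{it2}\\
\limsup_{\lambda\to\infty}\ \sup_{|m|_d\leq1}\|\cN_m(u+w_\lambda)-\cN_m(u)\|_{M,\chi}\leq4\|A\|_{M,\chi}\quad\text{for all }\chi.\label{it3}
\end{gather}
Here and below the supremum is over Schwartz functions $m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
We may assume $-s<\sigma<\sigma_*$. Fix a velocity field $\mathsf e\neq0$ with frequencies $|k|=1$, and let $a\in\R$. In case (1) take $I=(0,\infty)$ and
\[
v_0=\bar v+e^{t\Delta}\big(\uin-z(0)-\bar v(0)\big)+at\,\mathsf e.
\]
In case (2) take $I=\R$ and $v_0=\bar v+a\mathsf e$. We construct $v_{q+1}=v_q+w_{q+1}$, where $w_{q+1}$ has finitely many Fourier modes, and we put $u_q=z+v_q$.

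Each $u_q$ differs from $z+\bar v$ by a field which is smooth in $x$ on $I$. By Lemma~\ref{l:order}, $\cW[u_q,u_q]$ has negative order and $u_q^{\otimes2}$ exists. Moreover,
\[
u_{q+1}^{\otimes2}=u_q^{\otimes2}+(w_{q+1}\otimes u_q)^\sym+w_{q+1}\otimes w_{q+1}.
\]
Let the Reynolds stress $\mathring R_q$ be the trace-free part of $\cR\cL v_q+u_q^{\otimes2}$, so that
\begin{equation}\label{NSR}
\cL v_q+\PP\dv u_q^{\otimes2}=\PP\dv\mathring R_q.
\end{equation}
Fix a deterministic $M>2d+3s+3$ with $u_0^{\otimes2},\mathring R_0\in\cH^{-M}$.

\emph{The step.} Suppose that $v_q$ is adapted. Let $\varphi_\ell$ be a mollifier in time supported in $(0,\ell)$. Let $\theta_\ell=1$ if $I=\R$. Otherwise let $\theta_\ell$ be smooth, zero for $t\leq2\ell$ and one for $t\geq3\ell$. Using the representative of $\mathring R_q$ with zero spatial mean, set
\[
A=-\theta_\ell\,\big(\varphi_\ell*_tP_{\leq1/\ell}\mathring R_q\big).
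\]
This field is adapted, and $A\to-\mathring R_q$ in $\cH^{-M}$ a.s.\ as $\ell\to0$. Choose a deterministic $\ell$ such that $\|\mathring R_q+A\|_{(q+1)}\leq2^{-q-2}$ with probability at least $1-2^{-q-1}$.

Let $w_{q+1}=w_\lambda$ be given by Proposition~\ref{p:iter} with $u=u_q$. By \eqref{it1}, $\cR\cL w_\lambda\to0$ in $\cH^{-M}$. With \eqref{it2} this gives $\mathring R_{q+1}\to\mathring R_q+A$ a.s.\ as $\lambda\to\infty$. So there is a deterministic $\lambda$ such that $P_{\leq1}w_{q+1}=0$ and, with probability at least $1-2^{-q}$,
\begin{gather*}
\|\mathring R_{q+1}\|_{(q+1)}\leq2^{-q-1},\qquad \|w_{q+1}\|_{\cV^\sigma(\bar I\cap[-q-1,q+1])}\leq2^{-q},\\
\sup_{|m|_d\leq1}\|\cN_m(u_{q+1})-\cN_m(u_q)\|_{(q)}\leq4\|\mathring R_q\|_{(q)}+2^{1-q}.
\end{gather*}
Since $\ell$ and $\lambda$ are deterministic, $v_{q+1}$ is adapted. In case (2) it is a factor. In case (1), $w_{q+1}$ vanishes near $t=0$.

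\emph{The limit.} By the Borel--Cantelli lemma, a.s.\ these bounds hold for all large $q$. Thus $\sum_qw_q$ converges in $\cV^\sigma(\bar I)$. Let $v=\lim v_q$ and $u=z+v$. For a fixed $m$ we have $\cN_m(u_q)\to\cN_m(u)$. Hence, for large $q$,
\[
\sup_{|m|_d\leq1}\|\cN_m(u)-\cN_m(u_q)\|_{(q)}\leq12\cdot2^{-q}.
\]
For any cut-off sequence, $\cN_{m_n}(u_q)$ therefore converges as $q\to\infty$ uniformly in $n$. For fixed $q$ it converges to $u_q^{\otimes2}$ as $n\to\infty$. We may exchange the limits, and obtain
\[
\lim_n\dv\cN_{m_n}(u)=\lim_q\dv u_q^{\otimes2}\quad\text{in }\mathcal D'(I\times\T^d).
\]
The right side does not depend on the cut-off sequence. By \eqref{NSR}, its Leray projection is $-\cL v\in C_I\mathcal D'$. So $u$ is a solution with the stated regularity, and in case (2) it is a factor.

Finally, $P_{\leq1}u$ equals $P_{\leq1}\zin+at\mathsf e$ in case (1) and $P_{\leq1}z+a\mathsf e$ in case (2). Different translates of a probability measure on a finite dimensional space are different. Hence different values of $a$ give different laws.
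\end{proof}

\section{Removal of the divergent fluctuations -- proof of Proposition~\ref{p:square}}\label{s:square}

We first show that a given array can be produced by interaction with $z$, up to an error of lower order.

\begin{lemma}\label{l:real}
Let $\alpha\leq2s-1$ and $0<\kappa<1/4$. Let the array $F$ be a factor of order $\alpha$ with
\[
\Pi(l)F(t,k,l)\Pi(k-l)=F(t,k,l)=\overline{F(t,-k,-l)}.
\]
Then there is a velocity field $w\in\cV^{s-\alpha-\kappa}(\R)$ which is a factor, satisfies $P_{\leq1}w=0$, and is such that $\cW[w,z]-F$ has order $\alpha-1$.
\end{lemma}

\begin{proof}
\emph{Choice of parameters.} Let $M_0$ and $M$ be the exponents of $F$. Choose $\delta>0$ with $\delta(4d+2+2M)\leq\kappa/2$, and then an integer $r>d$ with $d+M_0-\delta r\leq\alpha-1$. Let $\eta\in C_c^\infty((0,1)\times\{|\xi|<1\})$ be real and even in $\xi$, with integral one and vanishing moments of orders $1,\dots,r$. Write $K=\lambda^\delta$. We only use those $\lambda$ for which $4\leq K\leq\lambda/100$.

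\emph{Construction of $w$.} For $0<|n|\leq K$ define
\begin{align*}
a_\lambda(t,n,\xi)&=K^{d+1}\int\sum_l\eta\big(K(t-t'),K(\xi-l/\lambda)\big)\psi(l/\lambda)F(t',n,l)\,\dif t',\\
\pi_\lambda(t,n,\xi)&=\Pi(\xi)\,a_\lambda(t,n,\xi)\big/c(\xi-n/\lambda),
\end{align*}
and let both vanish for other $n$. These symbols are factors, because $\eta$ only sees $t'<t$. They are supported in $1/4\leq|\xi|\leq3$. By \eqref{order}, their derivatives in $(t,\xi)$ of order at most $d+1$ are $O(K^{2d+2+2M}\lambda^\alpha)$. The implicit constant depends on $r$, but the exponent does not. Thus, locally in time,
\begin{equation}\label{symbol}
K^{2d}\|\pi_\lambda(\cdot,n,\cdot)\|_{C^{d+1}}\lesssim\lambda^{\alpha+\kappa/2}.
\end{equation}
Set
\[
T_\lambda f=\lambda^{-2s}\sum_n\pi_\lambda(t,n,D/\lambda)(e^{in\cdot x}f),\qquad T=\sum_\lambda T_\lambda,\qquad w=T\bar z.
\]
For real $f$, the field $T_\lambda f$ is real and divergence free, with frequencies of size $\lambda$. A multiplier supported in a fixed annulus is bounded on $L^\infty$ by its $C^{d+1}$-norm, uniformly under dilations. So \eqref{symbol} gives, for every $\theta\in\R$,
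\[
\|T_\lambda f\|_{L^\infty}+\|(\partial_tT_\lambda)f\|_{L^\infty}\lesssim\lambda^{\alpha-2s+\kappa/2-\theta}\|f\|_{C^\theta}.
\]
It follows that $w\in\cV^{s-\alpha-\kappa}(\R)$. Also $T(\bar z-z)\in C_\R C^{2s-\alpha+2-\kappa}$, so $\cW[T(\bar z-z),z]$ has order $\alpha-1$ by Lemma~\ref{l:order}(3). It remains to treat $\cW[Tz,z]-F$. By the homogeneity of $c$,
\begin{equation}\label{split}
\cW[T_\lambda z,z](t,k,l)=\lambda^{-d}\Pi(l)a_\lambda(t,k,l/\lambda)\Pi(k-l)+\lambda^{-2s}\sum_n\pi_\lambda(t,n,l/\lambda)X(t,k-n,l-n).
\end{equation}
We test against $b$ at scale $\mu$. Only boundedly many $\lambda\simeq\mu$ contribute. By Lemma~\ref{l:order}(1) we may take $\mu$ large and $0<|k|\leq\mu^{\delta/2}\leq K$.

\emph{The fluctuation.} By Lemma~\ref{l:gauss} and \eqref{symbol}, the last term of \eqref{split} contributes at most a constant times $\lambda^{\alpha+\kappa-\beta}\|b\|_{C^d}$. This is enough, since $\beta\geq2$.

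\emph{The mean.} By Lemma~\ref{l:order}(2) and the assumption on $F$, it suffices to show that $\sum_\lambda\lambda^{-d}a_\lambda(t,k,l/\lambda)-F$ has order $\alpha-1$. Put $g_\lambda(t,\xi)=b(t,\lambda\xi/\mu)$. The pairing of this array with $b$ equals $\sum_{\lambda\simeq\mu}\langle F(k),\psi(\tilde g_\lambda-g_\lambda)\rangle_\lambda$, where
\[
\tilde g_\lambda(t',\xi')=\lambda^{-d}\int\sum_lK^{d+1}\eta\big(K(t-t'),K(l/\lambda-\xi')\big)g_\lambda(t,l/\lambda)\,\dif t.
\]
By Poisson summation, replacing this Riemann sum by an integral costs $O((K/\lambda)^r\|b\|_{C^r})$. By the moment conditions, the integral differs from $g_\lambda(t',\xi')$ by $O(K^{-r}\|b\|_{C^r})$. Since $K^2\leq\lambda$, the polynomial bound on $F$ shows that the pairing is $O(\lambda^{d+M_0-\delta r}\|b\|_{C^r})$. The choice of $r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:square}]
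Since $\beta\geq2$, we may assume $3/2-s<\sigma<\beta-s$. Fix $\kappa<1/4$ with $\sigma\leq\beta-s-2\kappa$, and put $\alpha_0=2s-\beta+\kappa$.

Suppose that $v\in\cV^\sigma(\R)$ is a factor with $P_{\leq1}v=0$, and that $F=\cW[z+v,z+v]$ has order $\alpha\leq\alpha_0$. By Lemma~\ref{l:gauss} this holds for $v=0$ and $\alpha=\alpha_0$. Lemma~\ref{l:real}, applied to $-F/2$, gives $w\in\cV^{s-\alpha-\kappa}\subset\cV^\sigma$. As $F^*=F$,
\begin{align*}
\cW[z+v+w,z+v+w]={}&\big(\cW[w,z]+\tfrac12F\big)+\big(\cW[w,z]+\tfrac12F\big)^*\\
&+\cW[w,v+w]+\cW[v,w].
\end{align*}
The first two terms have order $\alpha-1$. The last two have order $\alpha+\kappa-s-\sigma\leq\alpha-1$. So replacing $v$ by $v+w$ lowers the order by one. After finitely many steps the order is negative.
\end{proof}

\section{The main iteration -- proof of Proposition~\ref{p:iter}}\label{s:iter}

For large $\lambda$, the frequencies of $w_\lambda$ have size $\lambda$, and
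\[
\|w_\lambda\|_{L^\infty}\lesssim\lambda^{-s+\kappa},\qquad\|\partial_tw_\lambda\|_{C^{-N}}\lesssim\lambda^{-2s}.
\]
This proves \eqref{it1}. For the other claims let $|m|_d\leq1$, where now $m=1$ is allowed. We study the $k$-th coefficient, $k\neq0$, of
\[
\big(m(D)w_\lambda\otimes m(D)u\big)^\sym+m(D)w_\lambda\otimes m(D)w_\lambda.
\]
All bounds below are uniform in $m$.

If $|k|>\lambda^{1/3}$, the Cauchy--Schwarz inequality bounds the coefficient by $C(|k|+\lambda)^{s+1}\lesssim|k|^{3s+3}$. The contribution of these modes to $\|\cdot\|_{M,\chi}$ tends to zero.

Let $|k|\leq\lambda^{1/3}$. Then only frequencies of size $\lambda$ interact. The product of $w_\lambda$ with $u-z$ is $O(\lambda^{-s-\sigma+\kappa})$, and its product with itself is $O(\lambda^{-2s+2\kappa})$. In its product with $z$, replacing $\bar z$ by $z$ costs $O(\lambda^{-s-2+\kappa})$. All three errors tend to zero. What remains is $E^\sym$, where
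\[
E=c_*^{-1}\lambda^{-2s}\sum_{n,l}m(l+n)m(k-n-l)\psi(l/\lambda)\,\Pi(l+n)\hat A(t,n)\,\hat z(t,l)\otimes\hat z(t,k-n-l).
\]
The last tensor product equals $X(t,k-n,l)+\mathbf 1_{n=k}c(l)\Pi(l)$. The factor in front of it is bounded in $C^d$ as a function of $(t,l/\lambda)$. By Lemma~\ref{l:gauss}, the part containing $X$, tested against $\chi\varphi$, is $O(|k|^d\lambda^{-\beta+\kappa}\|\varphi\|_{H^M})$. Its contribution to $\|\cdot\|_{M,\chi}$ tends to zero because $M>2d$. The other part is
\[
c_*^{-1}\lambda^{-d}\sum_lm(l+k)m(-l)\,(\psi c)(l/\lambda)\,\Pi(l+k)\hat A(t,k)\Pi(l).
\]
It vanishes for all but finitely many $k$. It is obtained from $\hat A(t,k)$ by a linear map which does not depend on $t$ and has norm at most $(2c_d)^{-1}+o(1)$. This gives \eqref{it3}. For $m=1$ the Riemann sum converges to $\hat A(t,k)/2$ by \eqref{sphere}, which gives \eqref{it2}.\qed

\section{Optimality -- proof of Theorem~\ref{thm:sharp}}\label{s:sharp}

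By the Carbery--Wright inequality \cite[Theorem 8]{CW01}, every nonzero $Y$ in the second Wiener chaos satisfies $\mathbf P(|Y|\leq\varepsilon\|Y\|_{L^2(\Omega)})\leq C\varepsilon^{1/2}$, with a universal $C$. By Fatou's lemma, any sequence of such variables satisfies
\begin{equation}\label{CW}
\mathbf P\big(Y_n/\|Y_n\|_{L^2(\Omega)}\to0\big)=0.
\end{equation}

\subsection{A lower bound}
Let $m$ be smooth and radial, equal to one for $|\xi|\leq1$ and zero for $|\xi|\geq2$, and put $m_\mu=m(\cdot/\mu)$. Fix a rational $t_0$ and a nonnegative $\theta\in C_c^\infty(\R)$ with integral one. With $e_1$ the first coordinate vector, define
\[
\varphi_\lambda(t,x)=\theta_\lambda(t)\phi_\lambda(x),\qquad\theta_\lambda(t)=\lambda^2\theta(\lambda^2(t-t_0)),\qquad\hat\phi_\lambda(k)=\psi(k/\lambda)\Pi(k)e_1.
\]
Then $\phi_\lambda$ is divergence free and $\|\phi_\lambda\|_{L^1}\lesssim1$. The Fourier coefficients $S_k$ of $\frac12(\nabla\phi_\lambda)^\sym$ are symmetric and trace-free, and $\sum_k|S_k|^2\simeq\lambda^{d+2}$. The space-time pairing $Y_{\lambda,\mu}=\langle\cN_{m_\mu}(z),\nabla\varphi_\lambda\rangle$ is centered, so it lies in the second chaos. By Wick's formula,
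\begin{align*}
\E Y_{\lambda,\mu}^2=2\sum_{k,l}{}&m_\mu(l)^2m_\mu(k-l)^2c(l)c(k-l)\,|\Pi(l)S_k\Pi(k-l)|^2\\
&\times\iint\theta_\lambda(t)\theta_\lambda(t')e^{-(|l|^2+|k-l|^2)|t-t'|}\,\dif t\,\dif t'.
\end{align*}
All terms are nonnegative. Let $C_1$ be a large dyadic constant, and consider the shell $\nu/4<|l|\leq\nu/2$ with $C_1\lambda\leq\nu\leq\mu$. There the double integral is $\gtrsim\lambda^2\nu^{-2}$, and $\Pi(k-l)=\Pi(l)+O(1/C_1)$. By \eqref{sphere} and Jensen's inequality, the sum of $|\Pi(l)S_k\Pi(k-l)|^2$ over the shell is $\gtrsim\nu^d|S_k|^2$. Therefore
\begin{equation}\label{lower}
\E Y_{\lambda,\mu}^2\gtrsim\lambda^{d+4}\sum_{C_1\lambda\leq\nu\leq\mu}\nu^{4s-2\beta}.
\end{equation}

Now suppose that $u=z+v$ is a solution on $I$ with $v\in C_IC^\sigma$ and $\sigma>\sigma_*$. Take $t_0\in I$, and $\lambda$ so large that $\theta_\lambda$ is supported in $I$. There are only countably many choices of $t_0$ and $\lambda$.

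\subsection{The case of $s\geq\beta/2$}
Here $\sigma>\beta-s$. Keep $\lambda$ fixed. By Definition~\ref{def}, $\langle\cN_{m_\mu}(u),\nabla\varphi_\lambda\rangle$ stays bounded as $\mu\to\infty$. By Lemma~\ref{l:order}(3), $\cW[u,u]-\cW[z,z]$ has order $\alpha=s-\sigma+\kappa<2s-\beta$. Decomposing as in \eqref{dyadic}, we get
\[
|Y_{\lambda,\mu}|\lesssim1+\sum_{\nu\leq4\mu}\nu^\alpha.
\]
By \eqref{lower} this is $o(\|Y_{\lambda,\mu}\|_{L^2(\Omega)})$ as $\mu\to\infty$, also when $2s=\beta$. By \eqref{CW}, that happens only on a null set.

\subsection{The case of $s<\beta/2$}
Here $\sigma>s$, and $z^{\otimes2}$ exists by Lemmas~\ref{l:order} and~\ref{l:gauss}. The products $v\otimes z$ and $v\otimes v$ are classical and lie in $C_IC^{-s-\kappa}$. The equation reads
\begin{equation}\label{DPD}
\cL v+\PP\dv\big(z^{\otimes2}+(v\otimes z)^\sym+v\otimes v\big)=0.
\end{equation}
The variable $Y_\lambda=\langle z^{\otimes2},\nabla\varphi_\lambda\rangle$ is the a.s.\ limit of $Y_{\lambda,\mu}$. Within a fixed chaos this implies convergence in $L^2(\Omega)$. So \eqref{lower} gives $\|Y_\lambda\|_{L^2(\Omega)}\gtrsim\lambda^{1+2s}$. On the other hand, testing \eqref{DPD} against $\varphi_\lambda$ gives
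\[
|Y_\lambda|\lesssim\lambda^{2-\sigma}+\lambda^{1+s+\kappa}.
\]
If $s\geq1/3$, this is $o(\lambda^{1+2s})$, and \eqref{CW} completes the proof of (1).

For (2) we repeat the argument of \cite{DD02}. We may assume $s<\sigma<1-s-\kappa$. The difference $f=u-u'$ of two solutions with the same datum solves $\cL f=-\PP\dv(f\otimes u+u'\otimes f)$. Hence
\[
\|f(t)\|_{C^\sigma}\lesssim\int_0^t(t-r)^{-(1+s+\sigma+\kappa)/2}\|f(r)\|_{C^\sigma}\,\dif r.
\]
The singularity is integrable, so $f=0$.\qed

\section{Paracontrolled solutions}\label{s:para}

In this section $d=3$ and $\gamma=0$. The filtration may be enlarged by an independent random variable.

\subsection{Notion of solution}\label{s:notion}
We recall the setting of \cite[Section 4]{HZZ}. Fix a base point $t_0$ and let $\cI f(t)=\int_{t_0}^te^{(t-r)\Delta}f(r)\,\dif r$. Write $f\otimes g=f\prec g+f\circ g+f\succ g$ for Bony's decomposition. Put
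\[
z_1=-\cI\PP\dv(z\otimes z),\qquad z_2=\cI\PP\dv(z_1\otimes z)^\sym,\qquad Q=\cI\nabla z.
\]
By \cite[Proposition 4.1]{HZZ}, the \emph{stochastic objects}
\[
z,\ z_1\otimes z\in C_{[t_0,\infty)}C^{-1/2-\kappa},\qquad z_1,\ z_1\otimes z_1,\ z_2\circ z,\ Q\circ z\in C_{[t_0,\infty)}C^{-\kappa}
\]
are a.s.\ limits of their analogues for mollified noise. For $z_1\otimes z_1$ and $z_2\circ z$ one subtracts functions of time, which the divergence removes.

The expressions $f\prec Q$, $f\prec\nabla z$ and $\nabla f\prec z$ denote the vectors $\sum_jf^j\prec\cI\partial_jz$, $\sum_jf^j\prec\partial_jz$ and $\sum_j\partial_jf\prec z^j$. For divergence free $f$,
\begin{equation}\label{divpara}
\dv(f\prec z)^\sym=f\prec\nabla z+\nabla f\prec z.
\end{equation}
With the commutator $\mathrm{com}$ of \cite{GIP15}, define
\[
\mathcal C(f)=([\PP,f\prec]Q)\circ z+\mathrm{com}(f,Q,z)+f\cdot(Q\circ z),\qquad G(f)=f\otimes z_1+f\succ z-\mathcal C(f).
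\]
For mollified noise, $\mathcal C(f)=\PP[f\prec Q]\circ z$. The paraproduct and commutator estimates \cite[Lemmas 2.2--2.5]{HZZ} show that $G:B^{1/5}_{5/3}\to B^{-3/10-\kappa}_{5/3}$ is bounded, and depends continuously on the stochastic objects.

Write $f^\sharp=f+\PP[f\prec Q]$. For $u=z+z_1+h$ put $\vartheta=h^\sharp+z_2$ and
\[
\cE(h)=\cL h+\PP\dv\Big(h\otimes h+z_1\otimes z_1+\big(z_1\otimes z-z_2\circ z+h\prec z+G(h)+\vartheta\circ z\big)^\sym\Big).
\]
We call $u$, or $h$, a \emph{paracontrolled solution} on an open interval $I\subset(t_0,\infty)$ if $\cE(h)=0$ there and, for every compact interval $J\subset I$,
\[
h\in L^2_JL^2\cap C^{1/10}_JL^{5/3}\cap L^1_JB^{1/5}_{5/3},\qquad\vartheta\in L^1_JB^{3/5-\kappa}_1.
\]
This is \cite[Definition 4.3]{HZZ}, localized in time. A paracontrolled solution on $\R$ is a process which, for each base point $t_0$, is a.s.\ one on $(t_0,\infty)$. We use the following result, \cite[Theorem 5.5]{HZZ}.
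\begin{itemize}
\item[(E)] For $t_0=0$ and every $\mathcal F_0$-measurable velocity field $h(0)\in L^2$, there is an adapted paracontrolled solution $h\in C([0,\infty);L^{5/3})$ with this initial value.
\end{itemize}

\begin{lemma}\label{l:base}
Let $t_0<t_1$. Almost surely, the two base points define the same paracontrolled solutions $u$ on open subintervals of $(t_1,\infty)$.
\end{lemma}

\begin{proof}
Primes refer to $t_1$. Let $y=e^{(t-t_1)\Delta}z_1(t_1)$. Then $z_1=z_1'+y$ and $h'=h+y$, and
\[
\vartheta'-\vartheta=y-\PP\big[h\prec e^{(t-t_1)\Delta}Q(t_1)\big]-e^{(t-t_1)\Delta}z_2(t_1)+\Big\{\PP[y\prec Q']-\cI'\PP\dv(y\otimes z)^\sym\Big\}.
\]
With the weight $(t-t_1)^{1/3}$, the field $y$ is bounded in $C_tC^{3/5}\cap C_t^{3/10}L^\infty$. By \eqref{divpara}, $\dv(y\otimes z)^\sym-y\prec\nabla z$ is then bounded in $C_tC^{-1}$ with the same weight. By \eqref{B1} and \eqref{B2}, the term in braces lies in $C_JC^{3/5}$. So $\vartheta'-\vartheta\in C_JB^{3/5}_{5/3}$, and the two regularity requirements are equivalent.

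For fixed $h$, the same estimates show that $\vartheta'-\vartheta$ depends continuously on the stochastic objects. The difference $\cE'(h+y)-\cE(h)$ contains $\vartheta$ and $\vartheta'$ only through $(\vartheta'-\vartheta)\circ z$, so it is continuous in them too. For mollified noise it vanishes, since both terms equal $\cL(u-z)+\PP\dv(u\otimes u)$. Hence it vanishes in the limit.
\end{proof}

\subsection{The linear equation}
Let $t_0=0$ and fix $0<t_-<t_+$. The linear part of $\cE$ is
\[
\mathcal Af=\cL f+\PP\dv\big(f\prec z+G(f)+f^\sharp\circ z\big)^\sym.
\]
It satisfies $\mathcal A(\chi f)=\chi\mathcal Af+\chi'f$ for functions $\chi$ of time. We use the following spaces of fields on $[0,t_+]$ which vanish on $[0,t_-]$:
\[
\cX=C_tB^{1/5}_{5/3}\cap C_t^{1/10}L^{5/3},\qquad\mathcal Y=\big(C_tB^{2/5}_{5/3}\cap C_t^{1/5}L^{5/3}\big)\times C_tB^{3/5}_{5/3}.
\]

\begin{lemma}\label{l:lin}
Almost surely there is a bounded linear map $w\mapsto(g,\tilde g)$ from the velocity fields in $\cX$ to $\mathcal Y$ such that $g$ is a velocity field and
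\[
(w+g)^\sharp=w+\tilde g,\qquad\mathcal A(w+g)=\cL w+\PP\dv(w\circ z)^\sym
\]
for smooth $w$. The map preserves adaptedness. If $w$ vanishes up to some time, so do $g$ and $\tilde g$.
\end{lemma}

\begin{proof}
With $f=w+g$ and $H=\nabla f\prec z+\dv(G(f)+\tilde g\circ z)^\sym$, we solve the linear system
\[
g=-\cI\PP(f\prec\nabla z+H),\qquad\tilde g=-\PP[\cI,f\prec]\nabla z-\cI\PP H.
\]
For $w\in\cX$ and $(g,\tilde g)\in\mathcal Y$, the paraproduct estimates give $H\in C_tB^{-13/10-\kappa}_{5/3}$ and $f\prec\nabla z\in C_tB^{-3/2-\kappa}_{5/3}$. By \eqref{B1} and \eqref{B2}, the right sides are bounded in
\[
\big(C_tB^{9/20}_{5/3}\cap C_t^{9/40}L^{5/3}\big)\times\big(C_tB^{13/20}_{5/3}\cap C_t^{1/20}L^{5/3}\big).
\]
If the arguments vanish up to time $t$, so do the right sides. By interpolation, their $\mathcal Y$-norm on $[0,t+\tau]$ then gains a positive power of $\tau$, uniformly in $t$. So the system is solved uniquely by a Neumann series on finitely many consecutive intervals. The solution up to time $t$ is a continuous function of $w$ and the stochastic objects up to time $t$, which gives adaptedness. Subtracting the two equations gives $\tilde g=g+\PP[f\prec Q]$. The formula for $\mathcal A(w+g)$ now follows from \eqref{divpara}.
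\end{proof}

\subsection{Gluing of solutions}

\begin{proposition}\label{p:glue}
Let $h^\pm$ be adapted paracontrolled solutions on $(0,\infty)$, and let $0<t_-<t_+$ and $0<\varepsilon<1$. Let $\eta:\R\to[0,1]$ be smooth, zero near $(-\infty,t_-]$ and one near $[t_+,\infty)$. There is an adapted paracontrolled solution $h$ with $h=h^-$ on $(0,t_-]$, $h=h^+$ on $[t_+,\infty)$, and
\[
\mathbf P\Big(\sup_t\|h-(1-\eta)h^--\eta h^+\|_{L^{5/3}}>\varepsilon\Big)\leq\varepsilon.
\]
\end{proposition}

\begin{proof}
We construct adapted pairs with $\cE(h_q)=\PP\dv\mathring R_q$. Here $\mathring R_q\in L^1_{t,x}$ is symmetric and trace-free, and is supported in a deterministic compact subinterval of $(t_-,t_+)$. We may start from $h_0=(1-\eta)h^-+\eta h^+$, because
\[
\cE(h_0)=\eta'(h^+-h^-)-\eta(1-\eta)\PP\dv\big((h^+-h^-)\otimes(h^+-h^-)\big).
\]

Given $(h_q,\mathring R_q)$, let $R_\ell$ be a space-time mollification of $\mathring R_q$ at a small scale $\ell$, one-sided in time. Choose a deterministic $\chi\in C_c^\infty((t_-,t_+);[0,1])$ which equals one on the time support of $R_\ell$. Choose a smooth $\chi_1$ which equals one up to $\max\supp\chi$ and vanishes near $[t_+,\infty)$. Apply Lemma~\ref{l:jets} to $R_\ell$ to get $w=w_\lambda$ and $S_\lambda$, and let $(g,\tilde g)$ be given by Lemma~\ref{l:lin}. Put
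\[
f=\chi_1(w+g)=w+\chi_1g,\qquad h_{q+1}=h_q+f.
\]
Then $f^\sharp=w+\chi_1\tilde g$. Since $\cE(h_q+f)=\cE(h_q)+\mathcal Af+\PP\dv((h_q\otimes f)^\sym+f\otimes f)$, we may take for $\mathring R_{q+1}$ the trace-free part of
\[
(\mathring R_q-R_\ell)+S_\lambda+(w\circ z)^\sym+\chi_1'\cR g+(f\otimes f-w\otimes w)+(h_q\otimes f)^\sym.
\]

Let $\lambda\to\infty$. Then $w\to0$ in $\cX\cap C_tW^{1,1}$, and $w$ is bounded in $L^2_{t,x}$. Hence $(g,\tilde g)\to0$ in $\mathcal Y$, and $g\to0$ in $C_tL^2$ because $B^{2/5}_{5/3}\subset L^2$. It follows that all terms but the first tend to zero in $L^1_{t,x}$. For the last term, approximate $h_q$ in $L^2_{t,x}$ by bounded functions, and use that $f$ is bounded in $L^2_{t,x}$ and tends to zero in $L^1_{t,x}$.

So we can choose first $\ell$ and then $\lambda$, both deterministic, such that with probability at least $1-\varepsilon2^{-q-1}$,
\[
\|\mathring R_{q+1}\|_{L^1_{t,x}}\leq4^{-q-1},\quad\|f\|_{L^2_{t,x}}^2\leq6\|\mathring R_q\|_{L^1_{t,x}}+4^{-q},\quad\|f\|_\cX+\|f^\sharp\|_{C_tB^{3/5}_1}\leq\varepsilon2^{-q-1}.
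\]
By the Borel--Cantelli lemma, the increments of $h_q$ are a.s.\ summable in $L^2_{t,x}\cap\cX$, and those of $\vartheta_q$ in $C_tB^{3/5}_1$. Every term of $\cE(h_q)$ passes to the limit, and $h=\lim h_q$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:para}}
(1) Let $(\mathsf T_r)$ be the time shifts on the canonical space of the noise, so that $z(t,\mathsf T_r\omega)=z(t+r,\omega)$. For $a\in\mathbb N$, let $u^0$ be given by (E) with $h(0)=a\mathsf e$, and put $u^{-1}(t,\omega)=u^0(t+1,\mathsf T_{-1}\omega)$. Choose $\tau\in(0,1)$ with
\[
\mathbf P\big(\|u^0(\tau)-z(0)-a\mathsf e\|_{H^{-1}}\leq1\big)\geq3/4.
\]
By Lemma~\ref{l:base} and Proposition~\ref{p:glue}, we can glue $u^{-1}$ to $u^0$ in the window $(\tau/2,\tau)$. Call the result on $[0,1]$ $\tilde u$, and extend it by $\tilde u(t+n,\omega)=\tilde u(t,\mathsf T_n\omega)$, $n\in\Z$. On $[\tau,1+\tau/2]$ the extension equals $u^0$, so the pieces fit together. By Lemma~\ref{l:base}, $\tilde u$ is a probabilistically strong paracontrolled solution on $\R$.

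Let $\Theta$ be uniform on $\R/\Z$ and independent of the noise. Define
\[
\bar u(t,\omega,\Theta)=\tilde u(t+\Theta,\mathsf T_{-\Theta}\omega).
\]
This does not depend on the representative of $\Theta$. For each value of $\Theta$ it is an adapted paracontrolled solution driven by $\omega$, again by Lemma~\ref{l:base}. Moreover,
\[
\bar u(t+r,\omega,\Theta)=\bar u(t,\mathsf T_r\omega,\Theta+r).
\]
The flow on the right is the product of a mixing and an ergodic measure preserving flow, hence ergodic. So $\bar u$ is stationary and ergodic, jointly with the noise.

By the choice of $\tau$, the laws of $\sup_{|t|\leq1}\|\bar u(t)\|_{H^{-1}}$ are not tight as $a\to\infty$. Therefore infinitely many of them are different.

(2) Let $h^0=\bar u-z-z_1$. For $n\geq1$, let $h^n$ be given by (E) with $h^n(0)=P_{\leq n}(\uin-z(0))$. Choose $T=\tau_0>\tau_1>\dots$, tending to zero, such that for $n\geq1$ and $j\in\{n,n+1\}$,
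\[
\mathbf P\Big(\sup_{t\leq\tau_n}\|h^j(t)-h^j(0)\|_{L^{5/3}}>2^{-n}\Big)\leq2^{-n}.
\]
On $[\tau_{n+1},\tau_n]$ define $h$ by gluing $h^{n+1}$ to $h^n$ in an interior window, with $\varepsilon=2^{-n-1}$. On $[T,\infty)$ let $h=h^0$. This is an adapted paracontrolled solution on $(0,\infty)$.

By the Borel--Cantelli lemma, a.s.\ for all large $n$ and all $t\in[\tau_{n+1},\tau_n]$, the field $h(t)$ is within $2^{1-n}$ in $L^{5/3}$ of the segment joining $h^n(0)$ and $h^{n+1}(0)$. Thus $h(t)\to\uin-z(0)$ in $\mathcal D'$ as $t\to0$. Since $z_1(0)=0$, we get $u(t)\to\uin$.

For the last claim, take as targets the probabilistically strong solutions $\tilde u$ from (1). Their laws are invariant under integer shifts. So their restrictions to $[T,\infty)$ are not tight as $a\to\infty$, and infinitely many have different laws.\qed

\appendix

\section{Intermittent jets}

We use the jets of \cite{BCV}, \cite[Section 7.4]{BV19} with the parameters of \cite{HZZ}; see \cite[Appendix A]{HZZ}. There are a finite set $\Lambda\subset\mathbb S^2$ and smooth functions $\Gamma_\xi$ with $R=\sum_{\xi\in\Lambda}\Gamma_\xi(R)^2\xi\otimes\xi$ for all symmetric $R$ with $|R-\mathrm{Id}|\leq1/2$. For large $\lambda\in2^{7\mathbb N}$ there are smooth deterministic fields $W_\xi$ and $V_\xi$, with period $2\pi\lambda^{-1/7}$ in $x$. The $W_\xi$ have disjoint supports and satisfy
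\[
\int_{\T^3}W_\xi\otimes W_\xi=\xi\otimes\xi,\qquad\dv(W_\xi\otimes W_\xi)=\lambda^{-9/7}\partial_t|W_\xi|^2\,\xi.
\]
Each of the fields $U=W_\xi$, $U=\lambda^2V_\xi$ and $U=\lambda^{2/7}(\curl\curl V_\xi-W_\xi)$ obeys
\begin{equation}\label{jet}
\|\nabla^i\partial_t^jU\|_{C_tL^p}\lesssim\lambda^{i+2j+\frac87(1-\frac2p)},\qquad i,j\geq0,\quad 1\leq p\leq\infty.
\end{equation}
The following is a qualitative form of the standard iteration step.

\begin{lemma}\label{l:jets}
Let $R$ be smooth, symmetric and trace-free, let $\ell>0$, and let $\chi\in C_c^\infty((t_-,t_+);[0,1])$ equal one on the time support of $R$. There are smooth velocity fields $w_\lambda$ and symmetric $S_\lambda$, supported in time in $\supp\chi$ and adapted if $R$ is, such that
\[
\cL w_\lambda+\PP\dv(w_\lambda\otimes w_\lambda+R)=\PP\dv S_\lambda.
\]
As $\lambda\to\infty$, we have $S_\lambda\to0$ in $L^1_{t,x}$, $w_\lambda\to0$ in $\cX\cap C_tW^{1,1}$, and $\limsup\|w_\lambda\|^2_{L^2_{t,x}}\leq6(\ell t_++\|R\|_{L^1_{t,x}})$.
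\end{lemma}

\begin{proof}
Let $\rho=2(\ell^2+|R|^2)^{1/2}$ and $a_\xi=\chi\rho^{1/2}\Gamma_\xi(\mathrm{Id}-R/\rho)$. These amplitudes do not depend on $\lambda$, and $\sum a_\xi^2\xi\otimes\xi=\chi^2\rho\,\mathrm{Id}-R$. Put
\[
w^{(p)}=\sum_\xi a_\xi W_\xi,\qquad w^{(1)}=\sum_\xi\curl\curl(a_\xi V_\xi),\qquad w_\lambda=w^{(1)}-\lambda^{-9/7}\sum_\xi\PP\big(a_\xi^2|W_\xi|^2\xi\big).
\]
By Leibniz's rule and H\"older's inequality, $w^{(p)}$ and $\lambda^{1/7}(w_\lambda-w^{(p)})$ satisfy \eqref{jet} for $1<p<\infty$. Interpolation gives $\|w_\lambda\|_\cX\lesssim\lambda^{1/5-8/35}\to0$. For $1<p<16/15$ we get $w_\lambda\to0$ in $C_tW^{1,p}$. Also $w_\lambda-w^{(p)}\to0$ in $C_tL^2$, and by periodicity $\|w^{(p)}\|_{L^2_{t,x}}^2\to3\iint\chi^2\rho$. This proves the claims on $w_\lambda$.

The identities for $W_\xi$ show that the equation holds with
\begin{align*}
S_\lambda&=\cR\big(\partial_tw^{(1)}-\Delta w_\lambda\big)+\big(w_\lambda\otimes w_\lambda-w^{(p)}\otimes w^{(p)}\big)+\cR O_\lambda,\\
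O_\lambda&=\sum_\xi\Big((W_\xi\otimes W_\xi-\xi\otimes\xi)\nabla a_\xi^2-\lambda^{-9/7}\partial_t(a_\xi^2)|W_\xi|^2\xi\Big).
\end{align*}
The operators $\cR\curl$ and $\cR\dv$ are bounded on $L^p$. So the first term of $S_\lambda$ is $O(\lambda^{1+\frac87(1-\frac2p)})$ in $C_tL^p$, which tends to zero for $1<p<16/15$. The second is $O(\lambda^{-1/7})$ in $C_tL^1$. Finally, $O_\lambda$ is bounded in $C_tL^1$, and at each time it tends to zero in $\mathcal D'$. The operator $\cR$ is a convolution with an integrable kernel, so it is compact on $L^1(\T^3)$. By dominated convergence, $\cR O_\lambda\to0$ in $L^1_{t,x}$.
\end{proof}

\section{Estimates for the heat operator}

We quote \cite[Lemmas B.2 and B.4]{HZZ}. Let $p\in[1,\infty]$ and $\delta\in(0,1)$, and work on a bounded interval starting at the base point $t_0$. All time norms below, except that of $g$, carry the weight $(t-t_0)^\delta$. The weight is irrelevant for fields which vanish near $t_0$. For $\alpha\in(0,2)$ and $\alpha-2<\theta<0$,
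\begin{equation}\label{B1}
\|\cI f\|_{C_tB^\alpha_p\cap C_t^{\alpha/2}L^p}\lesssim\|f\|_{C_tB^\theta_p}.
\end{equation}
For $\alpha\in(0,1)$ and $\theta\in\R$, the commutator $[\cI,f\prec]g=\cI(f\prec g)-f\prec\cI g$ satisfies
\begin{equation}\label{B2}
\|[\cI,f\prec]g\|_{C_tB_p^{\alpha+\theta+2-\kappa}\cap C_t^{\alpha/4}B_p^{\alpha/2+\theta+2-\kappa}}\lesssim\|f\|_{C_tB^\alpha_p\cap C_t^{\alpha/2}L^p}\|g\|_{C_tC^\theta}.
\end{equation}

\end{document}
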